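\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Hy}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbf E}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Hyperbolic reflection lattices have dimension at most 28]{Hyperbolic reflection groups of finite covolume\\ have dimension at most 28}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is no finite-volume Coxeter polytope in $\Hy^n$ for $n\ge29$. Neither compactness nor arithmeticity is assumed. The previous bounds on the dimension were $995$ (Prokhorov and Khovanskii), $81$ (Guo and Zheng) and $57$ (Kolpakov), all obtained by counting faces. Our proof is analytic and uses no Coxeter diagrams. We show that the ratio of boundary area to volume of an acute-angled polytope grows at least like $n^{3/2}$. A linear programming bound for the density of the mirrors of a lattice shows that for a Coxeter polytope this ratio grows at most linearly.
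\end{abstract}

\maketitle

\section{Introduction}

A \emph{Coxeter polytope} in $\Hy^n$ is a convex polytope whose dihedral angles are submultiples of $\pi$. Those of finite volume are the fundamental domains of the lattices in $\Isom(\Hy^n)$ generated by reflections. The basic open problem about these lattices is to decide in which dimensions they exist. Examples are known for $n\le19$ (Vinberg, and Kaplinskaya and Vinberg; see \cite{Vin85}) and for $n=21$ (Borcherds \cite{Bor}).

In 1986 Prokhorov \cite{Pro}, using an inequality of Khovanskii \cite{Kho}, proved that $n\le995$. In 2026 this was improved to $n\le81$ by Guo and Zheng \cite{GZ}, and then to $n\le57$ by Kolpakov \cite{Kol}. All three proofs develop the method of Nikulin and Vinberg, which compares the average complexity of low-dimensional faces with weights on Coxeter diagrams. The two recent proofs involve extensive finite computations. We prove the following.

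\begin{theorem}\label{main}
For $n\ge29$ there is no Coxeter polytope of finite volume in $\Hy^n$. Equivalently, for $n\ge 29$ the reflections in any lattice of $\Isom(\Hy^n)$ generate a subgroup of infinite index.
\end{theorem}

Bounds of this size were known only under extra hypotheses. Vinberg proved $n\le29$ for compact polytopes and for arithmetic groups \cite{Vin84}. The current records in those classes are $n\le21$ for noncompact arithmetic polytopes (Esselmann \cite{Ess}) and $n\le17$ for compact polytopes (Kolpakov \cite{Kol}). We use none of these results. The existence problem remains open for $n=20$ and $22\le n\le28$.

Belolipetsky and Kapovich \cite{BK} obtained a stopping rule for Vinberg's algorithm from two inequalities. One is geometric, and compares the number of facets of a Coxeter polytope with its volume. The other is the spectral volume bound of \cite{ABSW}. Both need arithmeticity. We also play a geometric inequality against a spectral one, but we measure the facets by their \emph{area}. Then neither inequality needs arithmeticity.

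A polytope is \emph{acute-angled} if all its dihedral angles are at most $\pi/2$.

\begin{theorem}\label{iso}
Every acute-angled polytope $P\subset\Hy^n$ of finite volume, $n\ge3$, satisfies
\[
\Area(\partial P)\ \ge\ 0.556\,(n-1)\sqrt{n-\tfrac12}\ \Vol(P).
\]
\end{theorem}

A \emph{mirror} of a lattice $\Lambda<\Isom(\Hy^n)$ is the fixed hyperplane of a reflection in $\Lambda$. Let $\mu$ be the $(n-1)$-dimensional volume measure on the union of the mirrors. By Selberg's lemma there is a torsion-free subgroup $\Gamma<\Lambda$ of finite index. The measure $\mu$ descends to $M=\Gamma\backslash\Hy^n$, and the \emph{mirror density}
\[
D(\Lambda)=\mu(M)/\Vol(M)
\]
does not depend on $\Gamma$.

\begin{theorem}\label{dens}
If $n\ge29$, every lattice $\Lambda<\Isom(\Hy^n)$ satisfies $D(\Lambda)\le1.47\,(n-1)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P$ be a finite-volume Coxeter polytope with reflection group $\Lambda$. The translates of $P$ tile $\Hy^n$, the union of their facets is the union of the mirrors, and each facet belongs to two tiles. Hence $\Area(\partial P)/\Vol(P)=2D(\Lambda)$. If $n\ge29$, Theorems \ref{iso} and \ref{dens} give $0.556\sqrt{n-1/2}\le2.94$. But $0.556\sqrt{28.5}>2.96$.
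\end{proof}

Theorem \ref{iso} is proved in Section \ref{s:iso}. We cut $P$ into orthoschemes, as in Rogers' bound for sphere packings \cite{Rog}, and integrate a piecewise smooth vector field. Acuteness gives its jumps the right sign.

Theorem \ref{dens} rests on a gap. The inner product of the unit normals of two mirrors cannot lie in $(0,\frac12)$, unless the mirrors belong to a dihedral group of order at least $10$, and such groups turn out to be harmless. We exploit the gap by a linear programming bound in the spirit of Delsarte and of Cohn and Elkies \cite{CE} (Section \ref{s:lp}). Besides positive definite functions, it uses a Poincar\'e series of trace-free tensors attached to the mirrors. This series is modelled on the harmonic duals of geodesic cycles of Kudla and Millson \cite{KM} and on the Codazzi tensors that represent bending cocycles (see \cite{BF}). Section \ref{s:dim} reduces all dimensions $n\ge29$ to $n=29$. Section \ref{s:cert} exhibits one test polynomial, of degree $12$, and Section \ref{s:end} concludes.

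We write $(\cdot,\cdot)$ for the form of $\R^{n,1}$, so that $\Hy^n$ is a sheet of $\{(x,x)=-1\}$. We put $x_+=\max(x,0)$ and $(a)_j=a(a+1)\cdots(a+j-1)$.

\section{The isoperimetric inequality}\label{s:iso}

\subsection{A one-dimensional lemma}

\begin{lemma}\label{oned}
There are smooth functions $g,h$ on $[0,1]$ with $g\ge0$, $0<g(0)<1/0.556$ and $g(1)=h(0)=h(1)=0$, such that for all $\sigma\in[0,1]$ and $\lambda>0$,
\begin{equation}\label{pointwise}
-\frac{g'(\sigma)}{\lambda}-\lambda\sigma g(\sigma)+h'(\sigma)+\lambda^2\sigma h(\sigma)\ \ge\ 2-\lambda^2(1-\sigma^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $J(\lambda)=\int_0^1e^{\lambda^2\sigma^2/2}d\sigma$. The function $\lambda^2J(\lambda)-e^{\lambda^2/2}$ is negative at $\lambda=1$. It is positive at $\lambda^2=1.71$, because six terms of the power series give $J>1.3758$ there, while $e^{0.855}<2.3514$. So we can fix $b>0$ with
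\[
1<b^2<1.71,\qquad b^2J(b)=e^{b^2/2}.
\]
Define $\psi$, $g$ and $h$ by
\begin{align*}
\psi'+b^2\sigma\psi&=b^2-1, & \psi(1)&=1,\\
g'+b^2\sigma g&=-2b^3(1-\sigma\psi), & g(1)&=0,
\end{align*}
and $h=\sigma-\psi+g/b$. Then $h(1)=0$.

The function $u=1/\sigma-\psi$ satisfies $u'+b^2\sigma u=1-\sigma^{-2}\le0$ and $u(1)=0$. Hence $u\ge0$ on $(0,1]$, that is, $1-\sigma\psi\ge0$. The equation for $g$ now gives $g\ge0$, and then $g'\le0$.

Let $\Delta(\sigma,\lambda)$ be the left side of \eqref{pointwise} minus the right side. The two differential equations say exactly that $\Delta=0$ and $\partial_\lambda\Delta=0$ at $\lambda=b$. Since $g\ge0\ge g'$, the function $\Delta$ is convex in the variable $\lambda^2$. Therefore $\Delta\ge0$.

It remains to find $g(0)$ and $h(0)$. Integration by parts gives $\lambda J'=e^{\lambda^2/2}-J$ and
\[
\int_0^1\Delta(\sigma,\lambda)e^{\lambda^2\sigma^2/2}d\sigma=\frac{g(0)}\lambda-h(0)+(\lambda^2-1)J(\lambda)-e^{\lambda^2/2}.
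\]
This function and its derivative vanish at $\lambda=b$. The vanishing of the derivative gives $g(0)=bJ(b)$, and then the vanishing of the value gives $h(0)=0$. Finally,
\[
1/g(0)=be^{-b^2/2}>\sqrt{1.71}\,e^{-0.855}>0.556.\qedhere
\]
\end{proof}

\subsection{Orthoschemes}
Let $P$ be as in Theorem \ref{iso}, with outer unit normals $e_i$, and let $K=\{y\in\R^{n,1}:(y,e_i)\le0\text{ for all }i\}$ be the cone over it. We use the following standard facts \cite{And}, \cite[\S\S2--3]{Vin85}. The cone $K$ lies in the closed light cone, and its nonzero faces correspond to the ordinary faces and the ideal vertices of $P$. We have $(e_i,e_j)\le0$ for $i\ne j$. An ordinary face of codimension $k$ lies in exactly $k$ facets, and the Gram matrix of their normals is positive definite. Every ordinary face is acute-angled.

Fix $x_0$ in the interior of $P$. For an ordinary face $F$, let $x_F$ be the orthogonal projection of $x_0$ to the linear span of $F$. Then $x_F=x_0+\sum c_ie_i$, the sum being over the facets containing $F$. A positive definite matrix with nonpositive off-diagonal entries has a nonnegative inverse, so $c_i\ge0$. Hence $(x_F,e_j)<0$ for every other facet, and $x_F$ lies in the relative interior of the cone over $F$. For an ideal vertex $V$, let $x_V$ be the null vector representing it with $(x_V,x_0)=-1$.

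The vectors $x_F$ define a barycentric subdivision of $K$. Its simplicial cones correspond to the flags $P=F_0\supset F_1\supset\dots\supset F_n=V$. Fix a flag. Put $\ell=n$ if the vertex $V$ is ordinary, and $\ell=n-1$ if it is ideal. For $1\le k\le\ell$ we have
\[
x_{F_k}-x_{F_{k-1}}=\delta_kf_k,\qquad\delta_k>0,
\]
where $f_k$ is the outer unit normal of $F_k$ in the span of $F_{k-1}$. The $f_k$ are orthonormal, and they are orthogonal to $x_{F_\ell}$ and $x_V$.

For a point $y=\sum_{k=0}^n a_kx_{F_k}$ of the simplicial cone put
\[
r=a_0+\dots+a_\ell,\qquad\sigma_k=(a_0+\dots+a_{k-1})/r\quad(1\le k\le\ell).
\]
Put $t=a_n$ if $V$ is ideal, and $t=0$ otherwise. Then $0\le\sigma_1\le\dots\le\sigma_\ell\le1$, and
\begin{equation}\label{coords}
y=r\Bigl(x_{F_\ell}-\sum_{k=1}^\ell\sigma_k\delta_kf_k\Bigr)+tx_V,\qquad -(y,y)=r^2(1+B)+2rt,
\end{equation}
where $B=\sum_{k=1}^\ell\delta_k^2(1-\sigma_k^2)$. Lebesgue measure is a constant multiple of $r^\ell\,dr\,d\sigma$, times $dt$ in the ideal case.

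Let $d\gamma=e^{(y,y)/2}dy$ on $K$, and let $d\gamma'$ be $e^{(y,y)/2}$ times the induced measure on $\partial K$. Fix $\sigma$ and, in the ideal case, integrate out $t$. Under $\gamma$, the density of $r$ is then proportional to $r^Ne^{-r^2(1+B)/2}$, with $N=n$ for ordinary $V$ and $N=n-2$ for ideal $V$. The mean of $r^2(1+B)$ is $N+1$, which equals $2\ell-(n-1)$ in both cases. So on each simplicial cone $C$,
\begin{equation}\label{budget}
\int_C(2\ell-r^2B)\,d\gamma\ \ge\ (n-1)\gamma(C).
\end{equation}

\subsection{Proof of Theorem \ref{iso}}
On each simplicial cone $C$ put $\lambda_k=r\delta_k$ and define the vector field
\[
Z=\sum_{k=1}^\ell\bigl(g(\sigma_k)-\lambda_kh(\sigma_k)\bigr)f_k .
\]
By \eqref{coords}, differentiation along $f_k$ is $-\lambda_k^{-1}\partial/\partial\sigma_k$, and $(y,f_k)=-\lambda_k\sigma_k$. The divergence of $Z$ with respect to $\gamma$ is $\dv Z+(y,Z)$. This is the sum over $k$ of the left side of \eqref{pointwise} at $(\sigma_k,\lambda_k)$, so it is at least $2\ell-r^2B$. By \eqref{budget}, the outward flux of $e^{(y,y)/2}Z$ through $\partial C$ is at least $(n-1)\gamma(C)$.

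There is no contribution from infinity. Indeed, $Z$ is tangent to the compact Euclidean simplices on which $r$ and $t$ are constant, so one can apply the divergence theorem on these and then integrate over $r$ and $t$. All the integrals converge absolutely for $n\ge3$.

Now add up the fluxes over all the cones. There are three kinds of walls.

\emph{The wall $a_0=0$.} It lies in $\partial K$, has outer normal $f_1$, and $\sigma_1=0$ on it. The normal component of $Z$ is $g(0)$. These walls tile $\partial K$, so together they contribute $g(0)\gamma'(\partial K)$.

\emph{The wall $a_\ell=0$, and the wall $t=0$ in the ideal case.} The first is $\sigma_\ell=1$, and $Z$ is tangent to it because $g(1)=h(1)=0$. The field $Z$ is also tangent to the second.

\emph{The walls $a_k=0$ with $1\le k<\ell$.} On such a wall $\sigma_k=\sigma_{k+1}=:\sigma$, and the outer normal is proportional to $\delta_kf_{k+1}-\delta_{k+1}f_k$. The terms containing $h$ cancel, and the normal component of $Z$ is
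\[
g(\sigma)(\sin\beta-\cos\beta),\qquad\text{where }\tan\beta=\delta_k/\delta_{k+1}.
\]
The wall is shared with the flag in which $F_k$ is replaced by the other face $F_k'$ between $F_{k-1}$ and $F_{k+1}$. That flag has the same value of $\sigma$ on the wall, and an angle $\beta'$. In the plane spanned by $f_k$ and $f_{k+1}$, the vector $x_{F_{k-1}}-x_{F_{k+1}}$ divides the dihedral angle of $F_{k-1}$ along $F_{k+1}$ into the parts $\beta$ and $\beta'$. Since $F_{k-1}$ is acute-angled, $\beta+\beta'\le\pi/2$. Hence $\sin\beta\le\cos\beta'$ and $\sin\beta'\le\cos\beta$, and the two fluxes through the wall have nonpositive sum.

It follows that $g(0)\gamma'(\partial K)\ge(n-1)\gamma(K)$. In polar coordinates this reads
\[
g(0)\Area(\partial P)\ge(n-1)\,\kappa_n\Vol(P),\qquad
\kappa_n=\frac{\int_0^\infty s^ne^{-s^2/2}ds}{\int_0^\infty s^{n-1}e^{-s^2/2}ds}=\frac{\sqrt2\,\Gamma(\frac{n+1}2)}{\Gamma(\frac n2)}.
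\]
The ratio $\kappa_n^2/(n-\frac12)$ tends to $1$. It decreases when $n$ is replaced by $n+2$, because $(n+1)^2(n-\frac12)<n^2(n+\frac32)$. Thus $\kappa_n^2\ge n-\frac12$, and the theorem follows. \qed

\section{A linear programming bound for the density of mirrors}\label{s:lp}

For a real polynomial $p(v)=\sum_jp_jv^j$ define
\begin{align}
S_n[p](E)&=\sum_jp_j\,b_{n,j}(E),\qquad b_{n,j}(E)=\prod_{l=0}^{j-1}\frac{E+(2l+1)(2l+n)}{(2l+2)(2l+n)},\label{defS}\\
G_n[p](z)&=\int_0^1\bigl(p(v)+nzv-1\bigr)(1-zv)_+^{(n-3)/2}\,dw\qquad(z\ge0).\label{defG}
\end{align}
In every integral with respect to $w$ it is understood that $v=1-w^2$. Note that
\begin{equation}\label{poch}
b_{n,j}\bigl(s(n-1-s)\bigr)=\frac{(\frac{1+s}2)_j\,(\frac{n-s}2)_j}{j!\,(\frac n2)_j}.
\end{equation}
Every $E\ge0$ equals $s(n-1-s)$ for some $s\in[0,\frac{n-1}2]\cup(\frac{n-1}2+i\R)$.

\begin{proposition}\label{LP}
Let $n\ge4$, and suppose that
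\begin{enumerate}
\item[(a)] $S_n[p](E)\ge0$ for all $E\ge0$;
\item[(b)] $G_n[p](z)\le0$ for all $z\ge1$;
\item[(c)] $\displaystyle\sum_{j=1}^{m-1}\frac{G_n[p](\cos^2(\pi j/m))}{\sin^{n-2}(\pi j/m)}\le0$ for all integers $m\ge2$.
\end{enumerate}
Then every lattice $\Lambda<\Isom(\Hy^n)$ satisfies $\pi\,S_n[p](0)\,D(\Lambda)\le n-1+p(1)$.
\end{proposition}

We keep the notation $\Gamma$, $M$, $\mu$ of the introduction. For a mirror $H$, let $e_H$ be a unit normal and let $r_H$ be the signed distance to $H$, so that $\sinh r_H(x)=(x,e_H)$. Put $v_H=\cosh^{-2}r_H$. Sums over $H$ run over all the mirrors in $\Hy^n$. Convolution with a radial kernel is denoted by $*$.

For $j\ge0$ let $k_j(x,y)$ be the multiple of $\cosh^{-n-2j}d(x,y)$ whose integral over a hyperplane through $x$ is $1$. These kernels are integrable on $\Hy^n$. By the hyperbolic Pythagorean theorem,
\begin{equation}\label{radon}
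\int_Hk_j(x,y)\,dy=v_H(x)^{n/2+j}.
\end{equation}

\subsection{Convergence}

\begin{lemma}\label{conv}
The measure $\mu$ is finite on $M$. The series $f=\sum_Hv_H^{n/2}$ converges locally uniformly, $f\in L^2(M)$, and $\int_Mf\,d\mu<\infty$.
\end{lemma}

\begin{proof}
Let $\omega(x)$ be the $\mu$-measure of the unit ball about $x$ in $\Hy^n$. This function is $\Gamma$-invariant and locally bounded. Put a cusp at $\infty$ in the upper half-space, with height coordinate $y$, and take a precisely invariant horoball there. A reflection whose mirror meets this horoball belongs to the stabilizer of $\infty$ in $\Lambda$. That stabilizer is a Euclidean crystallographic group, so its mirrors form finitely many families of equally spaced parallel hyperplanes. Hence $\omega=O(y)$ in the cusp. The volume form is $y^{-n}dx\,dy$ and $n\ge4$, so $\omega\in L^2(M)$. Since $\int_M\omega$ is a constant multiple of $\mu(M)$, the latter is finite.

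The kernel $k_0(x,y)$ changes by a factor of at most $e^n$ when $x$ or $y$ moves a distance at most $1$. So \eqref{radon} gives $f=k_0*\mu\le C\,k_0*\omega$, which lies in $L^2(M)$. Each summand of $f$ has the same bounded-distortion property. This gives locally uniform convergence, and also $\int_Mf\,d\mu\le C\int_Mf\omega<\infty$.
\end{proof}

\subsection{Two positivity inequalities}

\begin{lemma}\label{scalar}
If \textup{(a)} holds, then
\[
\int_M\sum_Hv_H^{n/2}\,p(v_H)\,d\mu\ \ge\ \pi\,S_n[p](0)\,\frac{\mu(M)^2}{\Vol(M)}.
\]
\end{lemma}

\begin{proof}
Convolution with an integrable radial kernel acts on $L^2(M)$ as a function of the nonnegative Laplacian, namely its Selberg transform \cite{Sel}. The value of this function at $E=s(n-1-s)$ is the eigenvalue of the convolution on the function $y^s$ in the upper half-space. For $k_j$, with $a=n+2j$, this value $\hat k_j(E)$ is a positive constant times
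\[
\int_0^\infty\!\!\int_{\R^{n-1}}\frac{y^{a+s-n}\,dx\,dy}{(1+y^2+|x|^2)^a}=C\,\Gamma\Bigl(j+\frac{1+s}2\Bigr)\Gamma\Bigl(j+\frac{n-s}2\Bigr),
\]
with $C>0$ independent of $s$. In particular $\hat k_0(E)>0$ for $E\ge0$. The constant is determined by integrating $k_j$ in Fermi coordinates about a hyperplane through $x$:
\[
\hat k_j(0)=\int_{\R}\cosh^{-2j-1}r\,dr=\pi\,(\tfrac12)_j/j!.
\]
Comparison with \eqref{poch} gives $\hat k_j=b_{n,j}\,\hat k_0$.

So the kernel $k=\sum p_jk_j$ has transform $S_n[p]\,\hat k_0\ge0$. It defines a positive operator on $L^2(M)$, whose eigenvalue on the constants is $\pi S_n[p](0)$. Therefore
\[
\langle k*\phi,\phi\rangle\ge\pi S_n[p](0)\Bigl(\int_M\phi\Bigr)^2\Big/\Vol(M)\qquad\text{for real }\phi\in L^2(M).
\]
Take $\phi=\chi_\varepsilon*\mu$, where $\chi_\varepsilon$ is the normalized indicator kernel of the ball of radius $\varepsilon<1$. This function is bounded by a multiple of $\omega$, so it lies in $L^2(M)$, and its integral is $\mu(M)$. As $\varepsilon\to0$, the kernels $\chi_\varepsilon*k*\chi_\varepsilon$ tend to $k$ pointwise and are dominated by $Ck_0$. By Lemma \ref{conv}, the left side tends to $\int_M(k*\mu)\,d\mu$. Now use \eqref{radon}.
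\end{proof}

Let $\mathbf g$ be the hyperbolic metric. Define symmetric tensors
\[
T_H=\cosh^{-n}r_H\,\bigl(n\,dr_H\otimes dr_H-\mathbf g\bigr),\qquad T=\sum_HT_H .
\]
Let $\nu$ be the unit normal to the mirrors. It is defined $\mu$-almost everywhere, up to sign.

\begin{lemma}\label{tensor}
$\int_MT(\nu,\nu)\,d\mu\ge0$.
\end{lemma}

\begin{proof}
Fix $H$ and write $r=r_H$. The tensor $T_H$ is trace-free. It is also divergence-free, because $\dv\nabla r=(n-1)\tanh r$ and hence
\[
\dv\bigl(\phi(r)(n\,dr\otimes dr-\mathbf g)\bigr)=(n-1)\bigl(\phi'(r)+n\tanh r\,\phi(r)\bigr)\,dr .
\]
Both $|T_H|$ and $|\nabla T_H|$ are $O(v_H^{n/2})$. By Lemma \ref{conv}, $T$ is a $C^1$ trace-free and divergence-free tensor on $M$, and $|T|\le Cf\in L^2(M)$. The Hessian of $\sinh r$ is $(\sinh r)\mathbf g$. So the vector field $T(\nabla\sinh r)$ is divergence-free.

Let $\chi$ be the odd function with $\chi(r)=\int_r^\infty\cosh^{-n-1}s\,ds$ for $r>0$. The field $X=\chi(r)\,T(\nabla\sinh r)$ does not depend on the choice of sign of $r$. So it descends to the complete manifold $\Gamma_H\backslash\Hy^n$, where $\Gamma_H$ is the stabilizer of $H$. Away from $H$,
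\[
\dv X=-\cosh^{-n}r\;T(\nabla r,\nabla r)=-\tfrac1n\langle T,T_H\rangle .
\]
Across $H$ the normal component of $X$ jumps by $2\chi(0^+)T(\nu,\nu)$. Both $|X|$ and $|\dv X|$ are at most $Cv_H^{n/2}f$. By unfolding, the integral of $v_H^{n/2}f$ over $\Gamma_H\backslash\Hy^n$ is at most $\int_Mf^2<\infty$. The jump is integrable by Lemma \ref{conv}. The divergence theorem, applied with cutoff functions whose gradients tend uniformly to $0$, therefore gives
\[
\int_{\Gamma_H\backslash\Hy^n}\langle T,T_H\rangle=2n\chi(0^+)\int_{\Gamma_H\backslash H}T(\nu,\nu).
\]
Summing over the $\Gamma$-orbits of mirrors, we get $\int_M|T|^2=2n\chi(0^+)\int_MT(\nu,\nu)\,d\mu$.
\end{proof}

\subsection{Proof of Proposition \ref{LP}}
We may assume that $\mu(M)>0$. For mirrors $H,H'$ put $z=(e_H,e_{H'})^2$. At a point of $H$ we have $dr_{H'}(e_H)^2=zv_{H'}$, and in particular $zv_{H'}\le1$. Add the inequalities of Lemmas \ref{scalar} and \ref{tensor}. At a point of $H$ the resulting integrand is
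\[
\sum_{H'}\Phi_{H,H'},\qquad\Phi_{H,H'}=v_{H'}^{n/2}\bigl(p(v_{H'})+nzv_{H'}-1\bigr).
\]
Everything converges absolutely, by Lemma \ref{conv}. The terms with $H'=H$ contribute $(p(1)+n-1)\mu(M)$. It suffices to show that the other terms have nonpositive total. That total is the integral of $\Phi_{H,H'}(x)$ over the set of triples $(x,H,H')$ with $x\in H\ne H'$, modulo $\Gamma$.

Fix $H\ne H'$ and put $q=(n-3)/2$. On $H$ consider the functions $u=\sinh|r_{H'}|$, $w=\tanh|r_{H'}|$ and $v=v_{H'}$. They satisfy $v=1-w^2=(1+u^2)^{-1}$ and $du=v^{-3/2}dw$. Hence
\begin{equation}\label{orbital}
\int_0^\infty\Phi_{H,H'}\cdot(1+u^2-z)_+^q\,du=G_n[p](z).
\end{equation}

\emph{Ultraparallel mirrors $(z>1)$.} The stabilizer of the ordered pair in $\Gamma$ is trivial. If $s$ is the distance in $H$ from the foot of the common perpendicular, then $u=\sqrt{z-1}\cosh s$. The radial volume element $\sinh^{n-2}s\,ds$ is a positive multiple of $(1+u^2-z)_+^q\,du$. So the pair contributes a positive multiple of $G_n[p](z)$, which is nonpositive by (b).

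\emph{Parallel mirrors $(z=1)$.} In the upper half-space take $H=\{x_1=0\}$ and $H'=\{x_1=1\}$. Then $u=1/y$, and the volume element of $H$ is $u^{n-3}\,du\,dx_2\cdots dx_{n-1}$. The stabilizer of the ordered pair preserves $y$ and acts isometrically on $(x_2,\dots,x_{n-1})$. So the pair contributes a positive multiple of $G_n[p](1)\le0$.

\emph{Intersecting mirrors $(z=\cos^2\alpha<1)$.} Let $L=H\cap H'$, and let $s$ be the distance in $H$ from $L$. Then $u=\sin\alpha\sinh s$. On each side of $L$ the volume element of $H$ is that of $L$ times
\[
\cosh^{n-2}s\,ds=(\sin\alpha)^{2-n}(1+u^2-z)^q\,du .
\]
We group these pairs according to $L$. If $m$ mirrors contain $L$, they are the mirrors of a dihedral group, so each meets the others at the angles $\pi j/m$, $1\le j<m$. By \eqref{orbital}, the $\Gamma$-orbit of $L$ contributes $2m\Vol(\Gamma_L\backslash L)$ times the sum in (c), which is nonpositive. \qed

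\section{Raising the dimension}\label{s:dim}

\begin{lemma}\label{upS}
If $S_{29}[p]\ge0$ on $[0,\infty)$, then $S_n[p]\ge0$ on $[0,\infty)$ for every $n\ge29$.
\end{lemma}

\begin{proof}
We use Wilson's beta integral (\cite{Wil}; it is the case of degree zero of \cite[(9.1.2), (9.1.3)]{KLS}). Suppose that $a,b,c,d$ have positive real parts, with non-real values occurring in conjugate pairs. Alternatively, suppose that they are real, with $a<0$ and $a+b,\,a+c,\,a+d>0$. Then
\begin{multline*}
\frac1{2\pi}\int_0^\infty\left|\frac{\Gamma(a+ix)\Gamma(b+ix)\Gamma(c+ix)\Gamma(d+ix)}{\Gamma(2ix)}\right|^2dx+\sum_k w_k\\
=\frac{\Gamma(a+b)\Gamma(a+c)\Gamma(a+d)\Gamma(b+c)\Gamma(b+d)\Gamma(c+d)}{\Gamma(a+b+c+d)}.
\end{multline*}
The sum is present only in the second case. It runs over the integers $0\le k<-a$, and
\[
w_k=\frac{-2(a+k)}{k!\,\Gamma(1-2a-k)}\prod_{e\in\{b,c,d\}}\Gamma(e+a+k)\Gamma(e-a-k)>0 .
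\]
Regard $w_k$ as a mass at $x^2=-(a+k)^2$, and normalize the left side to a probability measure $\tau$ in the real variable $x^2$. For real $d$, replacing $d$ by $d+j$ in the formula gives
\begin{equation}\label{wilson}
\int(d+ix)_j(d-ix)_j\,d\tau=\frac{(a+d)_j(b+d)_j(c+d)_j}{(a+b+c+d)_j}.
\end{equation}

Let $n>29$ and $E=s(n-1-s)\ge0$, with $s$ as after \eqref{poch}. By continuity we may assume that $s\ne0,14$. Take
\[
a=\frac s2-7,\qquad b=\frac{n-s-15}2,\qquad c=7,\qquad d=\frac{15}2 .
\]
Since $a+b=(n-29)/2$ and $a+c=s/2$, one of the two sets of hypotheses holds. Moreover $E'=196+4x^2$ is nonnegative on the support of $\tau$. By \eqref{defS},
\[
b_{29,j}(E')=\frac{(d+ix)_j(d-ix)_j}{j!\,(29/2)_j}.
\]
So \eqref{wilson} and \eqref{poch} give $\int b_{29,j}(E')\,d\tau=b_{n,j}(E)$ for every $j$. Hence $S_n[p](E)=\int S_{29}[p](E')\,d\tau\ge0$.
\end{proof}

Put
\[
K_m[p](z)=\int_0^1p(v)(1-zv)_+^m\,dw,\qquad F=28K_{13}[1]-29K_{14}[1].
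\]

\begin{lemma}\label{upG}
Let $n\ge29$ and $\theta=(n-29)/(n-1)$. There is a random variable $Y\in(0,1]$ with mean $\Ex Y=30/(n+1)$ such that, for all $p$ and $z\ge0$,
\[
G_n[p](z)=\Ex\Bigl[\bigl((1-\theta)K_{13}[p]+\theta K_{14}[p]+F\bigr)(z/Y)\Bigr].
\]
\end{lemma}

\begin{proof}
Let $Y$ have the beta distribution with parameters $15$ and $(n-29)/2$, with $Y=1$ if $n=29$. Put $\rho=(n-1)/2$, so that $1-\theta=14/\rho$. For $x\ge0$ put $\xi=x/Y$. Euler's beta integral, and its derivative in $x$, give
\[
\Ex(1-\xi)_+^{14}=(1-x)_+^\rho,\qquad14\,\Ex\,\xi(1-\xi)_+^{13}=\rho\,x(1-x)_+^{\rho-1}.
\]
Taking linear combinations, we get
\begin{align*}
(1-x)_+^{\rho-1}&=\Ex\bigl[(1-\theta)(1-\xi)_+^{13}+\theta(1-\xi)_+^{14}\bigr],\\
(nx-1)(1-x)_+^{\rho-1}&=\Ex\bigl[28(1-\xi)_+^{13}-29(1-\xi)_+^{14}\bigr].
\end{align*}
Put $x=zv$ and substitute in \eqref{defG}.
\end{proof}

\section{The test polynomial}\label{s:cert}

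Let
\begin{gather}
S(E)=\Bigl(1-\frac E{32}\Bigr)^2\Bigl(1-\frac E{200}\Bigr)^2\Bigl(1-\frac E{500}\Bigr)^2\,Q\Bigl(\frac E{100}\Bigr),\label{cert}\\
Q(X)=0.242+6.34X+28.66X^2+53.7X^3+52X^4+27X^5+7X^6,\notag
\end{gather}
where the decimals are exact. Clearly $S\ge0$ on $[0,\infty)$. From now on $p$ denotes the unique polynomial with $S_{29}[p]=S$. It has degree $12$. By Newton's interpolation formula, $p_j$ is $\prod_{l<j}(2l+2)(2l+29)$ times the divided difference of $S$ at the points $-(2l+1)(2l+29)$, $0\le l\le j$.

All the numbers tabulated below are rational, and are obtained from \eqref{cert} by the finite formulas given. Each is displayed with an error of at most one unit in its last place. Write
\[
p(v)=\sum_jp_jv^j=\sum_jc_j(v-1)^j,\qquad
t_k=\binom{k+14}{k}^{-1}\sum_{j\le k}p_j\frac{(1/2)_{k-j}}{(k-j)!}.
\]
\[
\begin{array}{r|r|r|r}
j&p_j&c_j&t_j\\\hline
0&-0.956747&3.1507&-0.95675\\
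1&-25.242961&3.09\cdot10^2&-1.71476\\
2&3738.130265&1.14\cdot10^4&31.04292\\
3&-156387.766689&2.41\cdot10^5&-227.24775\\
4&2519389.028795&2.80\cdot10^6&798.23163\\
5&-19842764.648203&1.91\cdot10^7&-1603.07486\\
6&87787005.051315&8.06\cdot10^7&2032.05723\\
7&-236467220.168232&2.16\cdot10^8&-1713.70221\\
8&403695974.170531&3.73\cdot10^8&978.30589\\
9&-439891870.616816&4.14\cdot10^8&-372.16058\\
10&296993422.958889&2.86\cdot10^8&88.81801\\
11&-113366692.965602&1.11\cdot10^8&-11.37617\\
12&18725436.176151&1.87\cdot10^7&
\end{array}
\]
In particular $p(1)=c_0<3.151$. For $0\le\theta\le1$ put
\[
p^\theta(v)=p(v)+\frac\theta{20}(3v-2),\qquad R_\theta=(1-\theta)K_{13}[p^\theta]+\theta K_{14}[p^\theta]+F .
\]

\begin{proposition}\label{signs}
For $0\le\theta\le1$ we have
\begin{enumerate}
\item[(i)] $R_\theta(z)\le0$ for $z=0$ and for $z\ge1/4$;
\item[(ii)] $R_\theta(z)\le1.3$ for all $z\ge0$;
\item[(iii)] $R_\theta(z)\le-1/(40000z)$ for $z\ge0.65$.
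\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The range $0\le z\le1$.} We use the Bernstein basis $B_k(z)=\binom{14}kz^k(1-z)^{14-k}$, whose members are nonnegative and sum to $1$. Put
\[
u_k=\int_0^1p(v)w^{2k}dw=\frac1{2k+1}\sum_jp_j\frac{j!}{(k+3/2)_j}.
\]
Since $1-zv=(1-z)+zw^2$, the coefficient of $B_k$ in $K_{14}[p]$ is $u_k$. In $K_{13}[p]$ it is $(1-\frac k{14})u_k+\frac k{14}u_{k-1}$, the second term being absent for $k=0$. The same formulas apply to any polynomial in place of $p$. They show that the coefficient of $B_k$ in $F$ is $1/(2k-1)$. They also show that $K_{13}[3v-2]$ and $K_{14}[3v-2]$ are nonpositive on $[0,1]$, because $\int_0^1(3v-2)w^{2k}dw=\frac1{2k+1}-\frac3{2k+3}\le0$. So it is enough to prove (i)--(iii) on $[0,1]$ for the two polynomials
\[
K_{13}[p]+F=\sum_k\alpha_kB_k,\qquad K_{14}[p]+F=\sum_k\beta_kB_k .
\]
Their coefficients are as follows.
\[
\begin{array}{r|r|r|r}
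k&u_k&\alpha_k&\beta_k\\\hline
0&0.99852&-0.00148&-0.00148\\
1&0.20580&1.26242&1.20580\\
2&-0.23832&0.15846&0.09501\\
3&-0.37467&-0.14545&-0.17467\\
4&-0.36436&-0.22444&-0.22150\\
5&-0.30553&-0.21543&-0.19442\\
6&-0.24072&-0.17759&-0.14981\\
7&-0.18485&-0.13586&-0.10792\\
8&-0.14114&-0.09945&-0.07447\\
9&-0.10856&-0.07068&-0.04974\\
10&-0.08488&-0.04916&-0.03225\\
11&-0.06790&-0.03363&-0.02028\\
12&-0.05578&-0.02269&-0.01230\\
13&-0.04712&-0.01516&-0.00712\\
14&-0.04090&-0.01008&-0.00386
\end{array}
\]
The row $k=0$ gives (i) at $z=0$. All the coefficients are less than $1.3$, which gives (ii). From the table,
\[
\sum_{k\ge1}\alpha_kB_k(\tfrac14)<-0.0002,\qquad\sum_{k\ge1}\beta_kB_k(\tfrac14)<-0.016 .
\]
The ratio $B_k/B_2$ is decreasing on $(0,1)$ for $k=1$ and increasing for $k\ge3$. In view of the signs in the table, $\sum_{k\ge1}\alpha_kB_k/B_2$ and $\sum_{k\ge1}\beta_kB_k/B_2$ are decreasing. This gives (i) on $[\frac14,1]$. On $[0.65,1]$ we have $B_0+B_1+B_2<0.0002$, and all coefficients with $k\ge3$ are less than $-0.003$. So both polynomials are less than $-0.002$ there, which gives (iii).

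\medskip
\emph{The range $z\ge1$.} Put $y=1/z$. It suffices to prove that $28zR_\theta(z)\le-0.0007$. Substitute $dw=dv/(2\sqrt{1-v})$ and expand $p(v)/\sqrt{1-v}$ in powers of $v$. This gives
\begin{equation}\label{series}
\begin{split}
W(y):=28zK_{13}[p](z)&=\sum_{k\ge0}t_ky^k,\\
28zK_{14}[p](z)&=\sum_{k\ge0}\frac{14\,t_k}{k+15}\,y^k=14\int_0^1s^{14}\,W(sy)\,ds .
\end{split}
\end{equation}
The series converge absolutely for $0\le y\le1$. Again the same formulas apply to any polynomial in place of $p$.

For $k\ge j$, the coefficient of $v^k$ in $(v-1)^j/\sqrt{1-v}$ is $(-1)^j(\frac12-j)_k/k!>0$. Since all the $c_j$ are positive, $t_k>0$ for $k\ge12$. Therefore
\[
\sum_{k\ge12}t_ky^k\le y^{12}\Bigl(W(1)-\sum_{k\le11}t_k\Bigr)=y^{12}\Bigl(28u_{13}-\sum_{k\le11}t_k\Bigr)\le0.459\,y^{12}.
\]
Rounding the other coefficients upwards, we get $W(y)+\frac{14}{15}+\frac{14}{135}y\le U(y)$, where $U$ is the polynomial with the exact coefficients
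\begin{align*}
U(y)={}&-0.023-1.611y+31.043y^2-227.247y^3+798.232y^4-1603.074y^5\\
&+2032.058y^6-1713.702y^7+978.306y^8-372.160y^9\\
&+88.819y^{10}-11.376y^{11}+0.459y^{12}.
\end{align*}
The coefficients of $-10^4\,U$ in the degree $12$ Bernstein bases of the two halves of $[0,1]$ are
\begin{align*}
[0,\tfrac12]:&\quad230,\ 901,\ 397,\ 7.3,\ 16.6,\ 332,\ 776,\ 1198,\ 1506,\ 1665,\ 1681,\ 1584,\ 1417;\\
[\tfrac12,1]:&\quad1417,\ 1249,\ 1010,\ 742,\ 498,\ 328,\ 272,\ 353,\ 578,\ 944,\ 1440,\ 2050,\ 2760.
\end{align*}
All of them exceed $7$. Hence
\begin{equation}\label{Wbound}
W(y)\le-\tfrac{14}{15}-\tfrac{14}{135}y-0.0007\qquad(0\le y\le1).
\end{equation}

Applying \eqref{series} to the constant polynomial, we get
\[
28zF(z)=\sum_{k\ge0}\frac{(1/2)_k}{(15)_k}\cdot\frac{28k+14}{k+15}\,y^k .
\]
This is a convex function of $y$. It equals $\frac{14}{15}$ at $y=0$ and $28F(1)=\frac{28}{27}$ at $y=1$, so it is at most $\frac{14}{15}+\frac{14}{135}y$. Together with \eqref{series} and \eqref{Wbound}, this gives
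\[
28z\bigl(K_{13}[p]+F\bigr)\le-0.0007,\qquad
28z\bigl(K_{14}[p]+F\bigr)\le\tfrac1{15}\cdot\tfrac{14}{15}+\tfrac18\cdot\tfrac{14}{135}<0.076 .
\]

Finally, all Taylor coefficients of $(3v-2)/\sqrt{1-v}$ after the constant term are positive. So $28zK_{13}[3v-2]$ is largest at $z=1$, where it equals $28(\frac1{27}-\frac3{29})<-1.85$. By \eqref{series}, $28zK_{14}[3v-2]<-\frac{14}{15}\cdot1.85<-1.72$. Altogether,
\[
28zR_\theta\le-0.0007(1-\theta)+0.076\,\theta-\tfrac{1.72}{20}\,\theta\le-0.0007 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{dens}}\label{s:end}

Let $n\ge29$ and $\theta=(n-29)/(n-1)$. We check the hypotheses of Proposition \ref{LP} for the polynomial $p^\theta$.

\emph{Condition} (a). By \eqref{defS},
\[
S_{29}[p^\theta](E)=S(E)+\theta\,\frac{3E-29}{1160}.
\]
For $E\ge10$ both terms are nonnegative. For $0\le E\le10$ the second term is at least $-1/40$, while $S(E)\ge0.242\,(\frac{22}{32}\cdot0.95\cdot0.98)^2>0.09$. So $S_{29}[p^\theta]\ge0$ on $[0,\infty)$, and Lemma \ref{upS} gives (a).

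\emph{Conditions} (b) \emph{and} (c). Write $G=G_n[p^\theta]$. By Lemma \ref{upG}, $G(z)=\Ex R_\theta(z/Y)$ with $0<Y\le1$. So Proposition \ref{signs} gives $G(0)\le0$, $G\le0$ on $[\frac14,\infty)$, and $G\le1.3$ everywhere. It also gives
\begin{equation}\label{strict}
G(z)\le-\frac{\Ex Y}{40000}\le-\frac{1.3}{1800(n+1)}\qquad(0.65\le z\le1).
\end{equation}
This proves (b). It also proves (c) for $m=2,3,4,6$, since then no $\cos^2(\pi j/m)$ lies in $(0,\frac14)$.

Let $m=5$ or $m\ge7$. Then $\cos^2(\pi/m)>0.65$, so \eqref{strict} applies to the terms $j=1$ and $j=m-1$ of (c). We show that these two terms outweigh all the positive ones.

For $m=5$ there are two other terms, and $\sin(2\pi/5)/\sin(\pi/5)>1.6$. So it suffices that $1.6^{\,n-2}\ge1800(n+1)$.

For $m\ge7$ there are fewer than $m$ positive terms. Each has $\sin(\pi j/m)>\sqrt3/2$, and hence $\sin(\pi j/m)/\sin(\pi/m)>m/4$. So it suffices that $2(m/4)^{n-2}\ge1800(n+1)m$, which follows from $(7/4)^{n-3}\ge3600(n+1)$.

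Both sufficient conditions hold at $n=29$, since $1.6^{27}>3\cdot10^5$ and $(7/4)^{26}>2\cdot10^6$. They then hold for all larger $n$. This proves (c).

\emph{The bound.} The number $b_{n,j}(0)=(\frac12)_j/j!$ does not depend on $n$. So $S_n[p^\theta](0)=0.242-\theta/40$. Also $p^\theta(1)<3.151+\theta/20$, and $1/(n-1)=(1-\theta)/28$. Proposition \ref{LP} therefore gives
\[
\pi\Bigl(0.242-\frac\theta{40}\Bigr)\frac{D(\Lambda)}{n-1}\ \le\ 1+\frac{(1-\theta)(3.151+\theta/20)}{28}\ \le\ 1+\frac{3.151-3.101\,\theta}{28}.
\]
The right side is less than $1.47\,\pi\,(0.242-\theta/40)$ for $0\le\theta\le1$. Indeed, both expressions are linear in $\theta$, and they are separated by $1.115$ at $\theta=0$ and by $1.002$ at $\theta=1$. Hence $D(\Lambda)\le1.47\,(n-1)$. This proves Theorem \ref{dens}, and with it Theorem \ref{main}. \qed

\end{document}
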